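\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}

\title{Decremental All-Pairs Shortest Paths under Vertex Deletions\\ in Truly Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the vertex-decremental All-Pairs Shortest Paths (APSP) problem: an undirected $n$-vertex graph with edge lengths in $[1,L]$ loses its vertices one at a time, and all distances must be maintained to within a factor $1+\eps$. Chuzhoy and Khanna solved the single-source version in total time $n^{2+o(1)}\log L$. For all pairs, the known algorithms with constant query time take cubic time on dense graphs. For edge deletions this is necessary under the Online Matrix-Vector conjecture.

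We show that for vertex deletions the cubic bound can be broken. For every constant $\eps$, our algorithm explicitly maintains the entire matrix of $(1+\eps)$-approximate distances in total expected time $O(n^{2.53}\log L)$, and reports a corresponding path in time $n^{1+o(1)}$. It never errs, and it works against an adaptive adversary. Its exponent equals that of the classical algorithm for the \emph{static} maximum witness product, which is a special case of the problem. The main ingredient is a dynamic replacement for a hopset: a network of polylogarithmic depth that receives new shortcuts as the graph changes, but in which no distance from a source ever decreases. We also obtain total time $O(n^{2.9})$ for unweighted directed graphs.
\end{abstract}

\section{Introduction}

In vertex-decremental APSP, the input is a simple undirected $n$-vertex graph $G$ with lengths $1\le\ell(e)\le L$ on its edges, and an online sequence of vertex deletions. A \emph{distance query} for a pair $u,v$ asks for a $(1+\eps)$-approximation of their current distance. A \emph{path query} asks for a path achieving it. An adversary is \emph{oblivious} if it fixes the deletions in advance, and \emph{adaptive} if it may choose them after seeing earlier answers. In the informal discussion, $\eps$ is a constant and $m$ is the number of edges.

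Chuzhoy and Khanna~\cite{CK19} showed how to answer single-source path queries under vertex deletions, against an adaptive adversary, in total update time $n^{2+o(1)}\log L$. The single-source problem is now well understood. Deterministic algorithms with almost-linear total update time are known, even under edge deletions, for undirected graphs~\cite{BGS21} and for directed graphs~\cite{CLMW26}.

For all pairs, the standard bound is $\tO(mn\log L)$. It was obtained against an oblivious adversary in~\cite{RZ12,Ber16}, and deterministically for unweighted undirected graphs in~\cite{HKN16}. Up to a factor $n^{o(1)}$, it also follows deterministically by running the above single-source algorithms from every vertex. On dense graphs all these bounds are cubic. The faster decremental algorithms have stretch at least $2$ or incur an additive error; see for example~\cite{Che18,CS21,Chu21,KRS26}. Algebraic algorithms~\cite{San04,BN19,BFN22} achieve subquadratic time per update, but they spend polynomial time on a query, or at least $n^2$ time per update when the whole matrix is required.

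For edge deletions, cubic time is necessary under the Online Matrix-Vector conjecture~\cite{HKNS15}. That reduction uses about $n^2$ deletions, so it says nothing about the model of~\cite{CK19}. Still, to our knowledge, no algorithm with truly subcubic total time and constant query time was known in this model, even for unweighted graphs and an oblivious adversary. We give one.

Let $\omega(1,a,1)$ be the exponent of multiplying an $n\times n^a$ matrix by an $n^a\times n$ matrix, and let $\mu$ solve $\omega(1,\mu,1)=1+2\mu$. It is known that $\mu<0.529$~\cite{LU18}.

\begin{theorem}\label{thm:main}
Let $\delta>0$ be a constant and let $1/\polylog n\le\eps\le1$. There is a randomized algorithm that, given an undirected $n$-vertex graph with lengths in $[1,L]$ undergoing vertex deletions and $q$ edge deletions, explicitly maintains a matrix $\tilde d$ with
\[\dist(u,v)\le\tilde d(u,v)\le(1+\eps)\dist(u,v)\qquad\text{for all }u,v.\]
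Given $u,v$ with $\tilde d(u,v)<\infty$, it returns a $u$-$v$ path of length at most $\tilde d(u,v)$ in time $n^{1+o(1)}$. The total expected update time is $O\big((n+q)\cdot n^{1+\mu+\delta}\log(2L)\big)$. All outputs are deterministic functions of the input graph and the operations, and the algorithm works against an {\bf adaptive} adversary.
\end{theorem}

A deletion thus costs amortized time $O(n^{1.53}\log(2L))$, polynomially less than the size of the matrix being maintained. A distance query is a table lookup. The algorithm lists the entries that change, so $(1+\eps)$-approximations of the diameter, the radius and all eccentricities can be maintained within the same bound.

The exponent $2+\mu$ has a natural explanation. The \emph{maximum witness product} of Boolean $n\times n$ matrices $X,Y$ gives, for each pair $(a,c)$, the largest $b$ with $X_{ab}=Y_{bc}=1$. The classical algorithm for it takes time $n^{2+\mu+o(1)}$~\cite{CKL07}.

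\begin{observation}\label{obs:witness}
Suppose that vertex-decremental APSP in unweighted undirected graphs can be solved with stretch less than $2$, total update time $t_u(n)$ and query time $t_q(n)$. Then the maximum witness product can be computed in time $\tO(t_u(3n)+n^2t_q(3n))$.
\end{observation}
\begin{proof}
Build the three-layer graph whose two edge sets are given by $X$ and $Y$, and delete its middle vertices in increasing order. The distance from $a$ to $c$ is $2$ while a witness survives, and at least $4$ afterwards. Run the algorithm $O(\log n)$ times, letting every pair make one query of a binary search in each run.
\end{proof}

Hence Theorem~\ref{thm:main} solves the online weighted problem as fast as the classical algorithm solves a static special case with two-edge paths. We do not claim that $2+\mu$ is optimal: new algorithms for thin matrix products~\cite{AV26} may well lower both exponents.

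Our second result is that the cubic bound also fails in directed graphs.

\begin{theorem}\label{thm:directed}
Let $1/\polylog n\le\eps\le1$. There is a randomized algorithm that explicitly maintains $(1+\eps)$-approximations of all distances, and in particular the transitive closure, of an unweighted directed graph under vertex deletions, in total expected time $O(n^{2.9})$. It is correct with high probability against an adaptive adversary.
\end{theorem}

These results have limits. Theorem~\ref{thm:main} improves on $\tO(mn)$ only for $m$ above roughly $n^{1+\mu}$, and it does not help when all edges of a dense graph are deleted individually. Unlike in~\cite{CK19}, its time bound assumes that the adversary sees only the outputs, and not the random bits.

\paragraph{Other related work}
Counting paths in an acyclic graph by rank-one updates is due to King and Sagert~\cite{KS02}. Postponing these updates and applying them by rectangular matrix multiplication is due to Demetrescu and Italiano~\cite{DI05}. Finding witnesses by random subsampling goes back to Seidel~\cite{Sei95}. Classifying vertices by the sizes of their neighborhoods and shortcutting through clusters follows the work on hopsets~\cite{Coh00,HKN18,BGS21}, and our clusters are split by ball growing~\cite{AP90,Chu21}. What is new here is the monotone network of Section~\ref{sec:apsp}, and the use of path counts to list all changes of an all-pairs table in Section~\ref{sec:reach}.

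\paragraph{Organization}
Section~\ref{sec:overview} outlines the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:prelims} contains preliminaries. The proof appears in Section~\ref{sec:apsp}, with two ingredients deferred to Sections~\ref{sec:reach} and~\ref{sec:clusters}. Section~\ref{sec:directed} deals with directed graphs.

\section{Overview of the Proof of Theorem~\ref{thm:main}}\label{sec:overview}

We start with reachability in a shallow acyclic graph. Deleting a vertex changes the matrix of path counts by rank one, however many edges the vertex has. By~\cite{DI05}, we can therefore process a deletion in amortized time about $n^{1+\mu}$, and read any one entry in time about $n^\mu$. We cannot afford to read all entries after every deletion, so we need to be notified when an entry becomes zero.

\paragraph{Witnesses.}
For each pair $(u,y)$ we store a \emph{witness}: an in-neighbor of $y$ that is reachable from $u$. The pair is inspected only when its witness fails. To find a new one, we fix polylogarithmically many random vertex sets, and use path counts to locate a set containing exactly one candidate. The candidates only disappear, so each random set supplies at most one witness to each pair. This gives $\tO(n^2)$ inspections overall, of cost about $n^\mu$ each. The answers are exact, so they reveal nothing about the random sets.

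\paragraph{A first attempt at a solution.}
To handle distances, it is natural to add a hopset, which makes approximate shortest paths short in hops, and to unroll the result into a shallow acyclic graph. However, decremental hopsets receive new edges. A node that became unreachable may then become reachable again, and the bound on the number of witnesses is lost. The usual remedy is to ignore improvements, as in the monotone Even--Shiloach trees of~\cite{HKN16}. This is not available to us, because the matrix of path counts does see the improvements.

\paragraph{Solution: a monotone network.}
We design the unrolled graph so that improvements never occur. Shortcuts pass through clusters of a constant number of levels. A higher level has coarser clusters and serves vertices with larger neighborhoods. New shortcuts are needed when a cluster splits, or when the neighborhood of a vertex shrinks and it must be served by a finer cluster.

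The network consists of nested blocks of layers. On entering a block of level $j$, a path either takes a level-$j$ shortcut or pays a \emph{toll} that covers the inaccuracy of such a shortcut. A path can use a new fine shortcut only after making one of these two choices. In both cases, an old coarse shortcut reaches the same node at no greater cost. Tolls are paid rarely, so they add up to an $\eps$-fraction of the distance.

\section{Preliminaries}\label{sec:prelims}

Throughout, $n$ is the initial number of vertices and $\dist$ refers to the current graph. For a set $P$, we let $\dist(P,v)=\min_{y\in P}\dist(y,v)$. Paths in $G$ may repeat vertices. Logarithms are binary. The notation $\tO$ hides factors $\polylog n$, whose exponent may depend on $\delta$ and on the assumed lower bound on $\eps$. We assume that $\log L\le n$, and that arithmetic on lengths takes constant time.

We use the following two results. Both apply to undirected graphs with $n$ vertices, $m\ge n-1$ edges and polynomially bounded positive integer lengths, under edge deletions.

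\begin{theorem}[\cite{BGS21}]\label{thm:sssp}
For a source $\sigma$ and any $\eps'\ge1/\polylog n$, a deterministic algorithm explicitly maintains $(1+\eps')$-approximate distances from $\sigma$ in total time $m^{1+o(1)}$. Given $v$, it returns a $(1+\eps')$-approximate shortest $\sigma$-$v$ path $\pi$ in time $|\pi|\cdot n^{o(1)}$.
\end{theorem}

\begin{theorem}[\cite{Chu21}]\label{thm:crude}
For some $2\le\alpha\le\polylog n$, a deterministic algorithm with total update time $O(m^{1.1})$ returns, given $u,v$, a $u$-$v$ path $\pi$ of length at most $\alpha\cdot\dist(u,v)$ in time $\tO(|\pi|+1)$.
\end{theorem}

\section{Decremental All-Pairs Shortest Paths}\label{sec:apsp}

We treat each distance scale separately. A \emph{$D$-table} is a dynamic matrix $\tau_D$ with the following properties.
\begin{itemize}
\item[(T1)] $\tau_D(u,v)\ge\dist(u,v)$, and every finite entry is at most $2D$.
\item[(T2)] If $\dist(u,v)\le D$, then $\tau_D(u,v)\le\dist(u,v)+\eps D$.
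\item[(T3)] Entries never decrease, and each of them changes $\tO(1)$ times.
\end{itemize}

\begin{theorem}\label{thm:scale}
Let all lengths be integers between $1$ and $\Lambda=\lceil3n/\eps\rceil$, and let $1\le D\le2\Lambda$ be a power of $2$. Suppose that we are given $s$-tables for all powers of two $1\le s<D$, which are updated first after each deletion. Then a $D$-table can be maintained in total expected time $O((n+q)n^{1+\mu+\delta})$. If $\tau_D(u,v)<\infty$, a $u$-$v$ path of length at most $\tau_D(u,v)$ can be reported in time $n^{1+o(1)}$. All outputs are deterministic functions of the input.
\end{theorem}

Theorem~\ref{thm:main} follows by standard rounding. For each power of two $1\le K\le nL$, let $\eta_K=\eps K/n$. Obtain $G_K$ from $G$ by discarding the edges longer than $2K$, and giving every other edge $e$ the length $\lceil\ell(e)/\eta_K\rceil$. Maintain all tables of Theorem~\ref{thm:scale} for each $G_K$. For $u\ne v$, let $\tilde d(u,v)$ be the minimum of $\eta_K\tau_D(u,v)$ over all these tables, stored in a heap.

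Clearly $\tilde d\ge\dist$. If $K\le\dist(u,v)<2K$, then the distance $d'$ from $u$ to $v$ in $G_K$ satisfies $d'\le\Lambda$ and $\eta_Kd'\le(1+\eps)\dist(u,v)$. The table with $d'\le D<2d'$ has an entry of at most $(1+2\eps)d'$. Rescaling $\eps$ and $\delta$ gives Theorem~\ref{thm:main}.

The rest of this section proves Theorem~\ref{thm:scale}. For a power of two $s<D$, let $N_s(v)=\{w:\tau_s(v,w)<\infty\}$, with $N_s(v)=\{v\}$ if $s<1$. This set only shrinks. It contains all vertices within distance $s$ of $v$, and none beyond distance $2s$.

\paragraph{Parameters.}
Let $k=\lceil2/\delta\rceil$ and $\rho=2n^{1/k}$. Let $J=\Theta(\log^2n)$ be the power of two from Lemma~\ref{lem:clusters} below. Let $\kappa=\tO(1)$ be a power of two with $\kappa\ge\alpha J+9$ and $\kappa\ge2(k+1)/\eps$. Given a unit $\gamma$, we set $s_0=\gamma$, $R_{-1}=0$, $T_0=1$, and for $0\le i\le k$:
\[t_i=\kappa s_i,\qquad r_i=\kappa t_i,\qquad T_i=r_i/r_{i-1}\ \ (i\ge1),\qquad R_i=t_i+T_i(R_{i-1}+r_i).\]
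Here $s_{i+1}$ is the smallest number of the form $2^a\gamma$ that is at least $2R_i$. We choose $\gamma$ so that $r_k=D$.

Since $k$ is a constant, all $T_i$ and all ratios of these lengths to $\gamma$ are integers bounded by $\tO(1)$. Every $s_i$ is a power of two smaller than $D$.

\subsection{Clusters and Labels}

Let $H_i=\{v:|N_{s_i}(v)|\ge\rho^i\}$ for $0\le i\le k$. These sets only shrink, $H_0=V(G)$, and $H_k=\emptyset$. The next lemma is proved in Section~\ref{sec:clusters}.

\begin{lemma}\label{lem:clusters}
For each $0\le i<k$, we can deterministically maintain a partition of $H_i$ into \emph{level-$i$ clusters}, in total time $\tO(n(n+q))$, such that:
\begin{itemize}
\item any two vertices of a cluster are at distance at most $Js_i$ in $G$;
\item a cluster changes only by losing vertices or by being split into new clusters; and
\item the number of level-$i$ clusters that ever exist is $O(n\log n/\rho^i)$.
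\end{itemize}
\end{lemma}

After the clusters are updated, a level-$i$ cluster $P$ becomes \emph{active} if it was created from an active cluster, or if it contains a vertex $y\notin H_{i+1}$. It stays active as long as it exists. Upon activation, $P$ receives a \emph{shell} $S(P)$. In the first case this is the shell of the cluster it came from, and otherwise it is the current set $N_{s_{i+1}}(y)$. Thus $|S(P)|<\rho^{i+1}$. Since $Js_i+R_i\le s_{i+1}$ and distances only grow, $S(P)$ always contains every vertex within distance $R_i$ of $P$.

\begin{lemma}\label{lem:labels}
In total time $(n\rho+q)n^{1+o(1)}$, we can deterministically maintain, for each active level-$i$ cluster $P$, \emph{labels} $\lambda_P(v)\in\{0,\gamma,2\gamma,\dots,R_i,\infty\}$, finite only on $S(P)$, such that:
\begin{itemize}
\item[(L1)] if $\dist(P,v)\le R_i$, then $\lambda_P(v)\le\dist(P,v)$;
\item[(L2)] if $\lambda_P(v)<\infty$, we can report a path $\pi$ from $P$ to $v$ of length at most $\lambda_P(v)+3\gamma$, in time $(|\pi|+1)n^{o(1)}$; and
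\item[(L3)] if $P$ is contained in a level-$i$ cluster $Q$ that was active before the last deletion, then $\lambda_P(v)$ is at least the old label $\lambda_Q(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
Join a new source $\sigma$ to the vertices of $P$ in $G[S(P)]$ by unit-length edges, and pad the graph with a dummy path of $n$ edges. Apply Theorem~\ref{thm:sssp} with $\eps'=\gamma/(3D)$. Let $d(v)$ be the distance from $P$ to $v$ in $G[S(P)]$, and let $e(v)$ be the estimate of $1+d(v)$. The \emph{raw label} $\lambda^\circ(v)$ is $\max\{0,e(v)/(1+\eps')-1\}$ rounded down to a multiple of $\gamma$. It is replaced by $\infty$ if it exceeds $R_i$.

If $\dist(P,v)\le R_i$, then $d(v)=\dist(P,v)$, so the raw label satisfies (L1). If $\lambda^\circ(v)$ is finite, then $\lambda^\circ(v)+\gamma+1\le2D$, and the reported path from $\sigma$ has length at most
\[(1+\eps')^2(\lambda^\circ(v)+\gamma+1)\le\lambda^\circ(v)+\gamma+1+3\eps'\cdot2D=\lambda^\circ(v)+3\gamma+1.\]
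Its part after the last visit to $\sigma$ proves (L2) for the raw label.

Let $\lambda_P(v)$ be the maximum of $\lambda^\circ(v)$ and the previous label of $v$, for $P$ or for the active cluster it came from. This gives (L3) and preserves (L2). It preserves (L1) because clusters shrink and distances grow.

A level-$i$ cluster costs $(n+|S(P)|^2)n^{o(1)}\le\rho^{i+1}n^{1+o(1)}$ time. Sum this over all clusters, and add $O(n)$ time per deletion for finding the affected shells.
\end{proof}

\subsection{The Network}

We first define a sequence of \emph{steps}, each with a \emph{width}. A block of level $-1$ is empty. For $0\le i\le k$, a \emph{level-$i$ block} consists of a \emph{toll step} of width $t_i$, followed by $T_i$ repetitions of the following: a level-$(i-1)$ block, and then an \emph{edge step} of width $r_i$. The total width of a level-$i$ block is $R_i$. Any two blocks are nested or disjoint as sets of steps. The toll step of a block lies in no smaller block.

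Take one level-$k$ block, and number its steps $1,\dots,\beta$, where $\beta=\tO(1)$. The \emph{network} has a node $(v,p)$ for every vertex $v$ and every \emph{layer} $0\le p\le\beta$. Step $p$ leads from layer $p-1$ to layer $p$. Let $W(p,p')$ be the total width of steps $p+1,\dots,p'$. There are three kinds of arcs.
\begin{itemize}
\item If $p$ is a toll step of width $t_i$, there is an arc $(v,p-1)\to(v,p)$ of cost $t_i$ for each $v$.
\item If $p$ is an edge step of width $r_i$, there is an arc $(v,p-1)\to(v,p)$ of cost $0$ for each $v$. Each edge $e=\{v,w\}$ with $\ell(e)\le r_i$ gives arcs $(v,p-1)\to(w,p)$ and $(w,p-1)\to(v,p)$, of cost $\gamma\lceil\ell(e)/\gamma\rceil$.
\item Consider an active level-$i$ cluster $P$, a level-$i$ block from layer $p_0$ to layer $p_1$, a layer $p_0<p\le p_1$, and vertices $a,z$. There is a \emph{shortcut} $(a,p_0)\to(z,p)$ of cost $c=\lambda_P(a)+t_i+\lambda_P(z)$, provided that $c\le W(p_0,p)$.
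\end{itemize}

Since $t_i\ge2Js_i+9\gamma$, property (L2) and the diameter bound show that the cost of a shortcut satisfies
\begin{equation}\label{eq:surplus}
c\ge\dist(a,y)+\dist(y,z)+3\gamma\qquad\text{for every }y\in P.
\end{equation}
Consequently, for every path of the network from $(v,p)$ to $(w,p')$,
\begin{equation}\label{eq:sandwich}
\dist(v,w)\le\text{cost of the path}\le W(p,p').
\end{equation}

We define $\tau_D(u,v)$ as the cost of the cheapest path from $(u,0)$ to $(v,\beta)$ if this is at most $2D$, and as $\infty$ otherwise. Property (T1) follows from~\eqref{eq:sandwich}.

To prove (T2), let $F_{-1}=0$ and $F_i=t_i+T_i(F_{i-1}+\gamma)$. Then $F_0/r_0\le2/\kappa$, and $F_i/r_i\le F_{i-1}/r_{i-1}+2/\kappa$ for $i\ge1$. Hence $F_k\le\eps D$, and (T2) is the case $i=k$ of the next lemma, where $H_{k+1}=\emptyset$.

\begin{lemma}\label{lem:complete}
Let $\pi$ be an $a$-$z$ path in $G$ of length at most $r_i$, with no vertex in $H_{i+1}$. For every level-$i$ block, from layer $p_0$ to layer $p_1$, the network has a path from $(a,p_0)$ to $(z,p_1)$ of cost at most $\ell(\pi)+F_i$.
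\end{lemma}
\begin{proof}
We use induction on $i$. Suppose that $\pi$ contains a vertex $y\in H_i$, which is always the case for $i=0$. The level-$i$ cluster $P$ of $y$ is active, since $y\notin H_{i+1}$. By (L1), $\lambda_P(a)+t_i+\lambda_P(z)\le\ell(\pi)+t_i\le R_i$. So a single shortcut suffices.

Otherwise, repeatedly remove from $\pi$ a maximal prefix of length at most $r_{i-1}$, together with the next edge, until the remainder has length at most $r_{i-1}$. Each removal takes away more than $r_{i-1}$, so there are fewer than $T_i$ removals. Pay the toll. Then route the prefixes and the remainder through successive sub-blocks by induction, and the removed edges through the edge steps between them. In the unused sub-blocks and edge steps, stay at $z$, applying induction to the one-vertex path. The excess cost is at most $t_i+T_i(F_{i-1}+\gamma)$.
\end{proof}

\subsection{Monotonicity}

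The following lemma is the heart of the proof. We call the network before a deletion \emph{old}, and the network after it \emph{new}.

\begin{lemma}\label{lem:monotone}
Adding all shortcuts of the new network to the old network does not decrease the cost of reaching any node from any node $(u,0)$.
\end{lemma}
\begin{proof}
Fix $u$, and let $\phi(\cdot)$ be the cost of reaching a node from $(u,0)$ in the old network. Let $(a,p_0)\to(z,p)$ be a shortcut of the new network, of cost $c$, through a level-$i$ cluster $P$. It is enough to prove that
\begin{equation}\label{eq:goal}
\phi(z,p)\le\phi(a,p_0)+c.
\end{equation}
We may assume that the right side is finite. Below, all distances, sets $H_j$ and clusters other than $P$ are the old ones. Inequality~\eqref{eq:surplus} for $c$ remains valid for the old distances, as they are no larger than the new ones.

Pick $y\in P$, so that $y\in H_i$. If $y\in H_j$ and its level-$j$ cluster is inactive, then $y\in H_{j+1}$. Since $H_k=\emptyset$, there is a level $i\le j<k$ at which $y$ lies in an active cluster $Q$.

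If $j=i$, then $P\subseteq Q$. By (L3), the old network has a shortcut with the same ends and cost at most $c$, which proves~\eqref{eq:goal}.

Assume now that $j>i$. Let $B$ be the level-$j$ block containing the block of our shortcut. Let $p^*$ be the first layer of $B$, so that $p^*<p_0$. Take a cheapest old path $\pi$ from $(u,0)$ to $(a,p_0)$. It has a unique arc $f$ going from a layer at most $p^*$ to a layer greater than $p^*$. Let $(b,p')$ be the tail of $f$. Let $c'$ be the cost of the part of $\pi$ starting at $(b,p')$, plus $c$. Then
\[\phi(b,p')+c'=\phi(a,p_0)+c\qquad\text{and}\qquad c'\le W(p',p).\]
So it suffices to exhibit an old shortcut $(b,p')\to(z,p)$ of cost at most $c'$. There are two cases.

\emph{Case 1: $f$ is an arc of the toll step of $B$.} Then $p'=p^*$. By~\eqref{eq:surplus} and~\eqref{eq:sandwich},
\[c'\ge t_j+\dist(b,a)+\dist(a,y)+\dist(y,z)\ge t_j+\dist(Q,b)+\dist(Q,z).\]
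Since $c'\le W(p^*,p)\le R_j$, property (L1) applies to both $b$ and $z$. It gives
\[\lambda_Q(b)+t_j+\lambda_Q(z)\le c'\le W(p^*,p).\]
Thus the required shortcut exists through $Q$.

\emph{Case 2: $f$ is a shortcut.} Say that it passes through a level-$j'$ cluster $Q'$, belongs to a block $B'$, and ends at a copy of the vertex $b'$. The block $B'$ starts at layer $p'$ and contains the toll step of $B$. So it contains $B$, and hence layer $p$. By~\eqref{eq:surplus},~\eqref{eq:sandwich} and (L2),
\[c'\ge\lambda_{Q'}(b)+t_{j'}+\lambda_{Q'}(b')+\dist(b',z)+3\gamma\ge\lambda_{Q'}(b)+t_{j'}+\dist(Q',z).\]
Since $c'\le W(p',p)\le R_{j'}$, property (L1) gives
\[\lambda_{Q'}(b)+t_{j'}+\lambda_{Q'}(z)\le c'\le W(p',p).\]
Thus the required shortcut exists through $Q'$.
\end{proof}

The new network is a subgraph of the union in Lemma~\ref{lem:monotone}, so the entries of $\tau_D$ never decrease. They take $\tO(1)$ distinct values, and (T3) follows.

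\subsection{Completing the Proof of Theorem~\ref{thm:scale}}

Consider a directed acyclic graph with a fixed set of \emph{sources}, whose arcs are classified as \emph{ordinary} or \emph{special}. It is updated in batches. A batch first inserts nodes and special arcs, and then deletes nodes and arcs. We call it \emph{monotone} if its insertions do not make any old node reachable from a source from which it was unreachable. The following theorem is proved in Section~\ref{sec:reach}.

\begin{theorem}\label{thm:reach}
Suppose that all batches are monotone, that at most $\nu$ nodes ever exist, and that paths always have at most $h\le\nu$ arcs. Let $M\ge\nu$ bound the number of special arcs that ever exist plus the number of deletions, where arcs that vanish with a node do not count as deletions. Then a Las Vegas algorithm explicitly maintains which nodes are reachable from each source, in total expected time $hM\nu^{1+\mu+o(1)}$. It works against an adaptive adversary.
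\end{theorem}

We turn costs into reachability. Let $\mathcal C=\{0,\gamma,\dots,2D\}$. Create a node $(v,p,c)$ for each node $(v,p)$ of the network and each $c\in\mathcal C$. The sources are the nodes $(u,0,0)$. An arc $(v,p-1)\to(w,p)$ of cost $c_0$ in a toll step or an edge step becomes the ordinary arcs $(v,p-1,c)\to(w,p,c')$, for all $c'\ge c+c_0$.

Shortcuts are represented by \emph{hubs}. Consider an active level-$i$ cluster $P$, and a level-$i$ block from layer $p_0$ to layer $p_1$. We create a hub for every layer $p_0<p\le p_1$ and all $c,c',\lambda,\lambda'\in\mathcal C$ with
\[\lambda+t_i+\lambda'\le\min\{W(p_0,p),\,c'-c\}.\]
The hub has a special arc from $(a,p_0,c)$ whenever $\lambda_P(a)\le\lambda$, and a special arc to $(z,p,c')$ whenever $\lambda_P(z)\le\lambda'$.

A two-arc path through a hub joins $(a,p_0,c)$ to $(z,p,c')$ iff there is a shortcut $(a,p_0)\to(z,p)$ of cost at most $c'-c$. Therefore, for $p\ge1$, the node $(v,p,c)$ is reachable from $(u,0,0)$ iff $(v,p)$ can be reached from $(u,0)$ at cost at most $c$. In particular, the reachability information determines $\tau_D$.

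\paragraph{Updates.}
After a deletion in $G$, we update the clusters and the labels, and issue one batch. It inserts the hubs of all newly active clusters, together with their arcs. It then deletes the copies of the deleted vertex or edge, the hubs of clusters that no longer exist, and the special arcs invalidated by label increases. By (L3), an existing hub never needs a new arc.

By Lemma~\ref{lem:monotone}, the insertions do not affect the reachability of any node $(v,p,c)$. The in-arcs of old hubs come from such nodes, so old hubs are not affected either. Hence the batch is monotone.

\paragraph{Running time analysis.}
A level-$i$ cluster has $\tO(1)$ hubs, each with $O(\rho^{i+1})$ arcs. Only $\tO(n/\rho^i)$ such clusters ever exist. So we can take $\nu=\tO(n)$, $h=\tO(1)$ and $M=\tO(n\rho+q)$. Theorem~\ref{thm:reach} then takes expected time $(n\rho+q)n^{1+\mu+o(1)}$, which is $O((n+q)n^{1+\mu+\delta})$. This dominates the time for Lemmas~\ref{lem:clusters} and~\ref{lem:labels}, and for one copy of the algorithm of Theorem~\ref{thm:crude}, which we also run on $G$.

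\paragraph{Responding to queries.}
Start at the node $(v,\beta,\tau_D(u,v))$. Repeatedly move to the first in-neighbor, in a fixed order, that is reachable from $(u,0,0)$. In time $\tO(n)$, this yields a path of the network of cost at most $\tau_D(u,v)$.

Consider a shortcut on this path, from $a$ to $z$ through a level-$i$ cluster $P$. Use (L2) to connect $a$ and $z$ to $P$, and Theorem~\ref{thm:crude} to connect the two resulting vertices of $P$. The total length is at most $\lambda_P(a)+\lambda_P(z)+6\gamma+\alpha Js_i$, which is at most the cost of the shortcut. Replacing all shortcuts in this way gives a path in $G$ of length at most $\tau_D(u,v)\le2D$. It has $O(n/\eps)$ edges, so the query takes time $n^{1+o(1)}$.

Randomness is used only inside Theorem~\ref{thm:reach}, whose output is exact. So all tables and paths are deterministic functions of the input. This completes the proof of Theorem~\ref{thm:scale}.

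\section{Maintaining Reachability -- Proof of Theorem~\ref{thm:reach}}\label{sec:reach}

The algorithm always outputs the true reachability relation, and lists its changes in sorted order. The sequence of batches is therefore independent of the algorithm's random bits, and we treat it as fixed.

\paragraph{Test sets.}
Give the nodes distinct names of $O(\log\nu)$ bits. For each $1\le j\le\lceil\log\nu\rceil+1$, choose $\Theta(\log\nu)$ independent \emph{test sets}, each containing every node independently with probability $2^{-j}$. A test set $Z$ \emph{isolates} a set $U$ if $|Z\cap U|=1$. If $2^{j-2}<|U|\le2^{j-1}$, then a test set of rate $2^{-j}$ isolates $U$ with probability at least $1/8$. So any fixed nonempty $U$ is isolated by some test set with probability at least $1-\nu^{-3}$.

For a test set $Z$, a bit position $b$ and a value $x\in\{0,1\}$, let $Z_{b,x}$ consist of the nodes of $Z$ whose name has $x$ in position $b$. Let $\mathcal Z$ contain all these sets, as well as the set of all nodes. For each initial node $y$ and each $Z'\in\mathcal Z$, add a sink called the \emph{probe} $y_{Z'}$. It has an arc from every node of $Z'$ that has an ordinary arc to $y$. The extended graph has $\tO(\nu)$ nodes, and undergoes $\tO(M)$ updates. Nodes that are yet to be inserted are present as isolated nodes.

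\paragraph{Counting paths.}
This part follows~\cite{KS02,DI05}. Let $C[a,b]$ be the number of $a$-$b$ paths in the extended graph, including the trivial path if $a=b$. These numbers have $\tO(h)$ bits. We initialize $C$ by repeated squaring, in time $h\nu^{\omega(1,1,1)+o(1)}\le h\nu^{2+\mu+o(1)}$.

The graph is acyclic, so the number of $a$-$b$ paths through an arc $(y,y')$ is $C[a,y]\,C[y',b]$. Neither factor depends on whether that arc is present. Likewise, the number of paths through a node $y$ is $C[a,y]\,C[y,b]$. Thus each update adds or subtracts the product of a column and a row of $C$.

We store $C$ as an explicit matrix plus at most $\lceil\nu^\mu\rceil$ pending products. Reading an entry takes time $\tO(h\nu^\mu)$, so forming a new product takes time $\tO(h\nu^{1+\mu})$. When the limit is reached, we add all pending products to the explicit matrix by one rectangular multiplication, in time $h\nu^{1+2\mu+o(1)}$. Altogether, the updates take time $hM\nu^{1+\mu+o(1)}$.

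\paragraph{Finding witnesses.}
For a source $u$ and a node $y$, let $U(u,y)$ be the set of nodes that are reachable from $u$ and have an ordinary arc to $y$. Ordinary arcs are never inserted and all batches are monotone, so $U(u,y)$ only shrinks. It meets a set $Z'\in\mathcal Z$ iff $C[u,y_{Z'}]>0$.

A \emph{search} for the pair $(u,y)$ reads these $\tO(1)$ entries. They tell us whether $U(u,y)$ is empty. A test set $Z$ isolates $U(u,y)$ iff, for each $b$, exactly one of $Z_{b,0}$ and $Z_{b,1}$ meets $U(u,y)$. In that case the answers spell out the name of the isolated node, which becomes the \emph{witness} of the pair. If $U(u,y)$ is nonempty but no test set isolates it, we find a witness by reading $C[u,y']$ for all nodes $y'$.

We search for each pair once at the beginning, and again only when its witness has left $U(u,y)$. If that witness came from a test set $Z$, then $Z\cap U(u,y)$ is empty from then on. Hence \emph{each test set supplies at most one witness to each pair}.

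The set $U(u,y)$ takes at most $\nu$ nonempty values, which do not depend on the test sets. So the expected number of exhaustive searches for the pair is at most $\nu^{-2}$. In total, all searches take expected time $\tO(h\nu^{2+\mu})$.

\paragraph{Processing a batch.}
We keep a \emph{mark} on each pair $(u,y)$ such that $y$ is reachable from $u$. Each pair also has a \emph{counter}, equal to the number of special arcs $(y',y)$ with $(u,y')$ marked. Finally, each pair $(u,y')$ has a list of the pairs $(u,y)$ whose witness is $y'$.

Given a batch, we first apply all of it to $C$. Next we handle the insertions. By monotonicity, only new nodes need new marks. For each source, we find these marks and update the counters by a traversal of the new arcs.

We then handle the deletions. When an arc is deleted, we go over all sources, and update the counter or replace the witness that relied on it. When a node is deleted, we unmark all its pairs. Whenever a pair $(u,y')$ is unmarked, we decrement the counters along the special arcs leaving $y'$, and search again for every pair on its list. A pair $(u,y)$ with $y\ne u$ is unmarked as soon as it has no witness and its counter is zero.

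A reachable node $y\ne u$ has a reachable in-neighbor. By induction over time, it therefore keeps a witness or a positive counter, and is never unmarked. Conversely, suppose that an unreachable node is still marked for $u$ when the process ends, and take the first such node in topological order. Its witness, or a node contributing to its counter, is a marked in-neighbor. That in-neighbor is also unreachable, a contradiction.

Each pair is unmarked at most once, so the work outside the searches is $\tO(\nu M)$. This completes the proof of Theorem~\ref{thm:reach}.

\section{Maintaining the Clusters -- Proof of Lemma~\ref{lem:clusters}}\label{sec:clusters}

Write $s=s_i$ and $N(v)=N_s(v)$, and let $\eta=1/(2+2\log n)$. We keep track of $H_i$ by counting the finite entries in each row of $\tau_s$. Initially $H_i$ is a single cluster. A vertex that leaves $H_i$ is removed from its cluster.

For a cluster $P$, let $Y(P)=\bigcup_{v\in P}N(v)$. Let $\Gamma_P$ be the graph on $Y(P)$ that joins each $v\in P$ to all of $N(v)$. Adjacent vertices of $\Gamma_P$ are at distance at most $2s$ in $G$. For $x\in P$, let $Y_j$ be the set of vertices within $j$ hops of $x$ in $\Gamma_P$. Take the smallest even $j$ with $|Y_{j+2}|\le(1+\eta)|Y_j|$, and call $Y_{j+2}$ the \emph{ball} of $x$. We have $j+2\le J_0$ for a bound $J_0=\Theta(\log^2n)$ that depends only on $n$. Let $J$ be the smallest power of two that is at least $16J_0$.

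\paragraph{Splitting a cluster.}
At the beginning and after each deletion, we test every cluster $P$: we take its first vertex $x$, and check whether $P\subseteq N_{Js/4}(x)$. If so, $P$ has diameter at most $Js$.

Otherwise, we have found $x'\in P$ with $\dist(x,x')>Js/4\ge4J_0s$. The balls of $x$ and $x'$ are then disjoint. Assume that the ball $Y_{j+2}$ of $x$ is the smaller one, and let $a$ be its size. We split $P$ into $P_1=P\cap Y_{j+1}$ and $P_2=P\setminus P_1$, and test both parts in turn. They are nonempty, as $x\in P_1$ and $x'\in P_2$.

\paragraph{Analysis.}
Let $\Phi=\sum_P|Y(P)|(1+\log|Y(P)|)$. Initially $\Phi\le n(1+\log n)$. Deletions do not increase $\Phi$, since the clusters and the sets $N(v)$ only shrink.

Consider a split, and let $b=|Y(P)|\ge2a$. We have $Y(P_1)\subseteq Y_{j+2}$. Moreover, $Y(P_2)$ is disjoint from $Y_j$, and $|Y_j|\ge(1-\eta)a$. The two parts therefore contribute at most
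\[a\log b+\big(b-(1-\eta)a\big)(1+\log b)\le b(1+\log b)-a/2\]
to $\Phi$. So the values $a$ sum to $O(n\log n)$ over all splits. Since $a\ge|N(x)|\ge\rho^i$, there are $O(n\log n/\rho^i)$ splits. This bounds the number of clusters, as $n\ge\rho^i$ unless $H_i$ is empty.

The neighbors of a vertex in $\Gamma_P$ can be listed in time $O(n)$ from its row and column of $\tau_s$. By growing both balls under a doubling bound on their size, we find the smaller one in time $O(an)$. The splits thus take total time $O(n^2\log n)$. The tests take time $O(n)$ per deletion and per split. This proves Lemma~\ref{lem:clusters}.

\section{Directed Graphs -- Proof of Theorem~\ref{thm:directed}}\label{sec:directed}

Let $h=\lceil n^{0.103}\rceil$. Define thresholds $\theta_0=h$ and $\theta_{j+1}=\lceil(1+\eps)\theta_j\rceil$, stopping at the first one that is at least $n$. We report a distance exactly if it is at most $h$, and otherwise round it up to the next threshold. This is a $(1+\eps)$-approximation, and it is determined by the current graph. As long as the algorithm is correct, the adversary thus learns nothing about the random bits. So it suffices to analyze a fixed deletion sequence.

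\paragraph{Short distances.}
Take $h+1$ copies of the vertex set. Join each copy to the next by the arcs of $G$ and by arcs $v\to v$, all of them ordinary. Theorem~\ref{thm:reach}, with $\nu,M=O(nh)$, maintains all distances up to $h$ exactly, in expected time $h(nh)^{2+\mu+o(1)}=O(n^{2.9})$.

\paragraph{Distances from sampled vertices.}
For each $j$, let $X_j$ contain every vertex independently with probability $\Theta(\log n/\theta_j)$. Fix a shortest path for each pair in each graph of the sequence. With high probability, $|X_j|=\tO(n/\theta_j)$, and any $\theta_j$ consecutive vertices of any of these paths include a vertex of $X_j$.

For $x\in X_j$, form a graph with an arc $(a,b)$ of weight $\dist(a,b)$ whenever $a\in X_0\cup\{x\}$, $b\ne a$ and $\dist(a,b)\le h$. It preserves all distances from $x$. It has $\tO(n^2/h)$ arcs, and the weight of each increases at most $h$ times. A weighted Even--Shiloach tree~\cite{ES81,Kin99} maintains the distances from $x$ up to $\theta_{j+1}\le2\theta_j$ in time $\tO(n^2\theta_j/h)$. Distances to $x$ are maintained symmetrically. Over all $j$ and $x$, this takes time $\tO(n^3/h)$.

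\paragraph{Long distances.}
Once $\dist(u,v)>\theta_j$, we have $\dist(u,v)\le\theta_{j+1}$ iff some surviving $x\in X_j$ has nonnegative \emph{slack} $\theta_{j+1}-\dist(u,x)-\dist(x,v)$. Slacks never increase. So the pair $(u,v)$ scans $X_j$ once, pausing at each vertex for as long as it survives and its slack is nonnegative. When the scan ends, the pair moves to the next threshold.

While the pair is paused at $x$ with slack $g$, it asks to be notified when $\dist(u,x)$ or $\dist(x,v)$ has grown by more than $g/2$, or when $x$ is deleted. These requests are stored in buckets indexed by the triggering value. The slack cannot become negative without a notification, and each notification at least halves it or ends the pause. Thus each $x$ causes $O(\log n)$ notifications for the pair, and each pair costs $\tO(n/h)$ time over all thresholds. The total is $\tO(n^3/h)=O(n^{2.9})$, which completes the proof.

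\end{document}
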